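\documentclass[10pt]{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ret}{\mathsf{r}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\inj}{injrad}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{The natural flow and a conjecture of Kapovich}
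\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the natural flow of Connell--McReynolds--Wang controls the cohomology of a non-positively curved manifold, and not only its homology, with no growth condition on the Patterson--Sullivan measures. For a non-elementary, discrete, torsion-free isometry group of a Hadamard space with curvatures in $[-a^2,-1]$, we deduce that the cohomological dimension relative to the cusps is at most $\delta+1$, where $\delta$ is the critical exponent. We then prove that equality holds only for lattices in totally geodesic real hyperbolic subspaces. Finite generation is required only for the equality case with $\delta=1$, and we show by example that it is necessary there. In particular, we prove both parts of Kapovich's conjecture on the cohomological dimension of finitely generated Kleinian groups.
\end{abstract}

\maketitle

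\section{Introduction}

This paper is about how far the growth rate of the orbits of a discrete group restricts its cohomology. A \textbf{Hadamard space} is a complete, simply connected Riemannian manifold of non-positive curvature. Throughout, $X$ is such a space, of dimension $n$ and with sectional curvatures in $[-a^2,0]$. We call $X$ \textbf{pinched} if the curvatures lie in $[-a^2,-1]$. We let $\Ga<\Isom(X)$ be discrete and torsion-free, and put $M=X/\Ga$. The \textbf{critical exponent} $\delta(\Ga)$ is the abscissa of convergence of $\sum_{\ga\in\Ga}e^{-sd(p,\ga p)}$. The group need not be finitely generated. Coefficients $V$ are arbitrary $\Z\Ga$--modules, regarded as flat bundles over $M$.

Kapovich \cite{Kap} bounded the homological dimension of a Kleinian group, relative to its cusps, by $\delta(\Ga)+1$. His work was extended to rank one symmetric spaces in \cite{CFM}, and to Hadamard spaces by Connell--McReynolds--Wang \cite{CMW}, who introduced the natural flow for the purpose. Their cohomological bounds need an additional growth hypothesis. We obtain cohomological bounds without it, and in pinched curvature we determine when equality holds.

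\subsection{Hadamard Spaces}

Let $M_\eps=\{x:\inj(x)<\eps\}$ be the \textbf{$\eps$--thin part} of $M$, and let $j_X(\Ga)$ be the \textbf{critical index} of \cite{CMW}, whose definition is recalled in \S\ref{sec:potential}.

\begin{theorem}[Relative Cohomological Vanishing]\label{thm:main}
For every $\eps>0$, every $V$ and every $k\geq j_X(\Ga)$, the restriction map $H^k(M;V)\to H^k(M_\eps;V)$ is injective.
\end{theorem}

Applied to $V^*=\operatorname{Hom}(V,\Q/\Z)$, this says that $H_k(M_\eps;V)\to H_k(M;V)$ is onto, which is \cite[Thm 1.6]{CMW}. That statement gives injectivity only for coefficients of the form $V^*$, whereas cohomological dimension requires all coefficients.

\begin{corollary}[Cohomological Vanishing]\label{cor:cd}
If the injectivity radius of $M$ has a positive lower bound, or if $X$ is pinched and $\Ga$ has no parabolic elements, then $\cd(\Ga)\leq j_X(\Ga)-1$.
\end{corollary}

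In these two settings the subexponential growth hypothesis of \cite[Thm 1.10]{CMW} is therefore unnecessary. So is the finiteness of the Bowen--Margulis measure in \cite[Cor 1.12]{CMW}. Likewise, the higher rank estimates for $j_X(\Ga)$ in \cite{CMW2} now bound $\cd(\Ga)$ when the injectivity radius is bounded below.

\subsection{Negative Curvature}

When $X$ is pinched, let $\Pi$ consist of one representative of each conjugacy class of non-cyclic maximal parabolic subgroups of $\Ga$. For a commutative ring $R$ with identity, the \textbf{relative cohomological dimension} $\cd_R(\Ga,\Pi)$ is the largest $k$ such that $H^k(\Ga,\Pi;V)\neq0$ for some $R\Ga$--module $V$ (see \cite{BE}). It is $\cd_R(\Ga)$ if $\Pi$ is empty. We omit the subscript $R=\Z$, and note that $\cd_R\leq\cd$.

\begin{theorem}[Cohomological Vanishing: Negative Curvature]\label{thm:ineq}
If $X$ is pinched and $\Ga$ is non-elementary, then $\cd_R(\Ga,\Pi)\leq\delta(\Ga)+1$.
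\end{theorem}

\begin{theorem}[Rigidity]\label{thm:rigid}
Let $X$ be pinched, let $\Ga$ be non-elementary, and suppose that $\cd_R(\Ga,\Pi)=\delta(\Ga)+1=k$. If $k=2$, suppose also that $\Ga$ is finitely generated. Then $\Ga$ preserves a totally geodesic subspace $Y\subset X$ isometric to real hyperbolic space $\Hy^k$. The quotient $Y/\Ga$ has finite volume, and is compact if $k=2$.
\end{theorem}

Conversely, every such lattice attains equality, by Poincar\'e duality. Taking $X=\Hy^n$ settles \cite[Conj 1.4]{Kap}. In the statement, the virtual dimension $\vcd_R$ is computed in a torsion-free subgroup of finite index.

\begin{corollary}[Kapovich's Conjecture]\label{cor:Kap}
Let $\Ga<\Isom(\Hy^n)$ be finitely generated and discrete, possibly with torsion, and put $d=\vcd_R(\Ga,\Pi)-1$. Then $d\leq\delta(\Ga)$. If $d=\delta(\Ga)$, then $\Ga$ is geometrically finite and its limit set is a round $d$--sphere.
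\end{corollary}

The inequality was known for pairs $(\Ga,\Pi)$ of finite type \cite[Cor 1.2]{Kap} and under the growth condition of \cite{CMW}. Earlier rigidity theorems of this kind are due to Bowen \cite{Bowen}, Yue \cite{Yue}, Bonk--Kleiner \cite{BK}, Besson--Courtois--Gallot \cite{BCG} and Kapovich \cite[Thm 1.3]{Kap}. Each of them starts from a cocompact or geometrically finite group. In Theorem \ref{thm:rigid}, geometric finiteness is part of the conclusion.

\subsection{Small Exponents}

Liu--Wang \cite{LW} recently proved that a finitely generated, discrete, torsion-free group of isometries of a proper $\mathrm{CAT}(-1)$ space with $\delta<1$ is free and geometrically finite; see also Hou \cite{Hou}. For manifolds, we can remove finite generation from the freeness statement and also treat the endpoint.

\begin{corollary}[Exponent at Most One]\label{cor:free}
Let $X$ be pinched and $\Ga$ non-elementary. If $\delta(\Ga)<1$, then $\Ga$ is free. If $\delta(\Ga)=1$ and $\Ga$ is finitely generated, then $\Ga$ is free or acts cocompactly on a totally geodesic copy of $\Hy^2$.
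\end{corollary}

Pankka--Souto \cite{PS} showed that a torsion-free Kleinian group is free if its whole limit set has dimension less than $1$. They also constructed non-free groups whose limit sets are Cantor sets of dimension arbitrarily close to $1$. Our last result shows that the one finiteness assumption in Theorem \ref{thm:rigid} cannot be dropped.

\begin{theorem}[Sharpness]\label{thm:example}
There is a discrete, torsion-free, infinitely generated group $\Ga<\Isom(\Hy^3)$ with $\Pi=\emptyset$, $\cd(\Ga)=2$ and $\delta(\Ga)=1$.
\end{theorem}

The flow and its Jacobian estimate come from \cite{CMW}. The idea of contracting volume and then deforming in a nerve is Kapovich's, following Gromov; see also \cite{FL}. A homology class is carried by a compact cycle, but a cohomology class must be tested on an entire skeleton. We therefore flow each cell for its own length of time, so that the \emph{total} volume of the skeleton becomes small.

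When $\delta=k-1$, the flow no longer contracts $k$--volume uniformly. We show that, up to a negligible set, the failure is concentrated along a $k$--dimensional submanifold which we call the ridge. Non-compact pieces of the ridge have no cohomology in degree $k$, and compact pieces are detected by homology. Since $(k+1)$--volume is still uniformly contracted, an essential cycle cannot escape to infinity, and this produces the subspace $Y$.

\subsection*{Outline of Paper.}
In \S\ref{sec:flow} we recall the natural flow and apply it to infinite complexes. Theorems \ref{thm:main} and \ref{thm:ineq} are proved in \S\ref{sec:cd}, Theorem \ref{thm:rigid} and its corollaries in \S\ref{sec:rigid}, and Theorem \ref{thm:example} in \S\ref{sec:example}. The appendix proves the deformation theorem used throughout.

\section{The natural flow}\label{sec:flow}

We write $A^{+\rho}$ for the open $\rho$--neighborhood of a set $A$, and $\cH^m$ for Hausdorff measure. Since $\inj$ is $1$--Lipschitz, $M_\eps^{+\rho}\subset M_{\eps+\rho}$. The letter $C$ denotes a constant that may change from line to line.

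\subsection{The potential}\label{sec:potential}

Let $I$ be the metric tensor. Let $B_\theta(x,y)$ be the Busemann function of $\theta\in\partial_\infty X$ that vanishes at $x=y$. It is $C^2$ in $x$, with $0\leq\nabla dB_\theta\leq aI$. If $X$ is pinched, then $\nabla dB_\theta$ is continuous in $\theta$ and $\nabla dB_\theta\geq I-dB_\theta^2$ (see \cite{HI}).

A \textbf{conformal density} of dimension $\delta>0$ is a $\Ga$--equivariant family of finite nonzero measures $\mu_x$ on $\partial_\infty X$ with $d\mu_x/d\mu_y=e^{-\delta B_\theta(x,y)}$. Write $\tr_k$ for the sum of the $k$ smallest eigenvalues of a symmetric form. Then $j_X(\Ga)$ is the least $k\leq n$ for which some density satisfies
\begin{equation}\label{eq:index}
\inf\{\tr_k\nabla dB_\theta(x):x\in X,\ \theta\in\supp\mu\}>\delta,
\end{equation}
and is $n+1$ if there is no such $k$. It is at least $2$.

Fix a density and put $\bar\mu_x=\mu_x/\norm{\mu_x}$. By \cite[\S2.1]{CMW}, $f(x)=-\log\norm{\mu_x}$ is a $C^2$ function on $M$, and
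\begin{equation}\label{eq:df}
df=\delta\int dB_\theta\,d\bar\mu_x,\qquad
\nabla df=\delta\int(\nabla dB_\theta-\delta\,dB_\theta^2)\,d\bar\mu_x+df^2 .
\end{equation}
In particular $|\nabla f|\leq\delta$ and $\nabla df$ is bounded. The \textbf{natural flow} $F_t$ is the flow of $-\nabla f$. By \cite[Lemma 2.5]{CMW}, the volume element of a $k$--plane $L$ moved by the flow has logarithmic derivative $-\tr_L\nabla df$. Setting $w_k=\tr_k\nabla df$, we get
\begin{equation}\label{eq:jac}
\Jac_kF_t(x)\leq\exp\Big(-\int_0^tw_k(F_sx)\,ds\Big).
\end{equation}

When $X$ is pinched and $\Ga$ is non-elementary, we use Patterson's density \cite{Pat}, of dimension $\delta=\delta(\Ga)>0$. The forms
\[S=\int dB_\theta^2\,d\bar\mu_x,\qquad \cR=\int(\nabla dB_\theta-I+dB_\theta^2)\,d\bar\mu_x\]
are then positive semidefinite, $\tr S=1$, and
\begin{equation}\label{eq:hess}
\nabla df=\delta\big(I-(1+\delta)S+\cR\big)+df^2,\qquad w_k\geq\delta(k-1-\delta).
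\end{equation}

\subsection{The thin part}\label{sec:thin}

In this subsection $X$ is pinched and $\eps$ is at most the Margulis constant $\eps_0$. We use the standard description of the thin part (see \cite{Bow1,Bow2}). Each component of $M_\eps$ is $\pi_1$--injective, and is either a tube, homotopy equivalent to a circle, or a cusp. The cusps correspond to the conjugacy classes of maximal parabolic subgroups $\Ga_\xi$, which are finitely generated and virtually nilpotent. Let $P_\eps$ be the union of all the cusps.

Moving at unit speed towards the fixed point $\xi$ defines a $C^1$ semiflow $\psi_s$ on $P_\eps$. It shrinks vectors tangent to horospheres by a factor of at least $e^{s}$, so $\inj\circ\psi_s\to0$ uniformly on compact sets. A compact subset of a lifted cusp can be moved along these rays into one horosphere, and then into a small ball in the lifted cusp. Thus each cusp is a $K(\Ga_\xi,1)$, and the inclusions $P_{\eps'}\subset P_\eps$ are homotopy equivalences. As circles have no (co)homology above degree one, for $\eps\leq\eps'\leq\eps_0$ we have
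\begin{equation}\label{eq:thin}
\begin{gathered}
H_k(M,P_\eps;V)\to H_k(M,M_{\eps'};V)\text{ is injective if }k\geq2\text{ and bijective if }k\geq3,\\
H^k(M,M_{\eps'};V)\cong H^k(M,P_\eps;V)\cong H^k(\Ga,\Pi;V)\quad\text{if }k\geq3.
\end{gathered}
\end{equation}
The lift of $F_t$ is $e^{Ct}$--Lipschitz and commutes with $\Ga$, so $\inj\circ F_t\leq e^{Ct}\inj$. Hence, for every compact $A\subset P_\eps$ and every $T$, all sufficiently large $s$ satisfy
\begin{equation}\label{eq:deep}
F_t\psi_s(A)\subset P_\eps\qquad(0\leq t\leq T).
\end{equation}

The following fact is well known, and we include the argument.

\begin{lemma}\label{lem:cyclic}
If $\Ga$ is non-elementary and $\delta(\Ga)\leq1$, then $\Pi=\emptyset$.
\end{lemma}

\begin{proof}
A non-cyclic $\Ga_\xi$ contains a copy $G$ of $\Z^2$. An element of word length $m\geq1$ in $G$ moves $x$ by at most $2s+Cme^{-s}$ for every $s\geq0$, hence by at most $2\log m+C$. So $\sum_Ge^{-\delta d(x,\ga x)}=\infty$. Now choose a compact set $A\subset\partial_\infty X\setminus\{\xi\}$ with $\mu_x(A)>0$. Since $G$ acts properly off $\xi$, we have $\sum_G\mu_x(\ga A)<\infty$. This contradicts $\mu_x(\ga A)\geq e^{-\delta d(x,\ga x)}\mu_x(A)$.
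\end{proof}

\subsection{Flowing an infinite complex}\label{sec:pieces}

A \textbf{$k$--pair} is a pair $(K,K_0)$ of subcomplexes of a smooth triangulation of $M$ with $\dim K\leq k$, $\dim K_0\leq k-1$ and $K_0\subset P_\eps$. If $X$ is not pinched, we require $K_0=\emptyset$ and ignore $P_\eps$.

For pinched $X$ there is a $k$--pair which is \textbf{full}, meaning that its inclusion into $(M,P_\eps)$ is injective on $H^k$ and surjective on $H_k$ for all coefficients. Indeed, a fine triangulation has a subcomplex $A$ with $P_{\eps/2}\subset A\subset P_\eps$, and $(M,A)\subset(M,P_\eps)$ has these two properties. Take $K_0=A^{(k-1)}$, and let $K$ be $M^{(k)}$ without the open $k$--simplices of $A$.

The \textbf{pieces} of a $k$--pair are the simplices $\sigma$ of $K$, together with the cones $\sigma\times[0,\infty)\to M$, $(x,s)\mapsto\psi_s(x)$, over the simplices of $K_0$. An $m$--dimensional cone has Jacobian $O(e^{-(m-1)s})$, so it has finite volume if $m\geq2$.

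Suppose that $w=w_k\geq0$, and put
\[q(x,t)=w(F_tx)\exp\Big(-\int_0^tw(F_sx)\,ds\Big),\qquad\text{so that}\quad\int_0^\infty q(x,t)\,dt\leq1.\]
For a $k$--dimensional piece $\alpha$ and $\eta>0$, the area formula and \eqref{eq:jac} give
\begin{equation}\label{eq:top}
\eta\,\cH^k\big(F_t\alpha\cap\{w\geq\eta\}\big)\leq\int_\alpha q(\cdot,t).
\end{equation}
The field $\nabla f$ is invariant under $F_t$. So, for an $(m-1)$--dimensional piece $\alpha$, the sweep $(y,t)\mapsto F_t\alpha(y)$ has Jacobian at most $\delta\cdot\Jac_mF_t\cdot\Jac_{m-1}\alpha$. For $m=k$ this gives
\begin{equation}\label{eq:sweep}
\eta\,\cH^k\big(F_{[T,\infty)}\alpha\cap\{w\geq\eta\}\big)\leq\delta\int_\alpha\int_T^\infty q .
\end{equation}

\begin{proposition}[Compression]\label{prop:compress}
Suppose that $w=w_k\geq0$, and let $(K,K_0)$ be a $k$--pair with $K_0=\emptyset$ or $k\geq3$. For any $\eta,\Theta>0$, the inclusion $(K,K_0)\to(M,P_\eps)$ is homotopic to a map of pairs whose image $E$ satisfies $\cH^k(E\cap\{w\geq\eta\})<\Theta$.
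\end{proposition}

\begin{proof}
All pieces of dimension $k$ or $k-1$ have finite volume. The right side of \eqref{eq:top} is thus integrable in $t$, and so is arbitrarily small at arbitrarily large times. The right side of \eqref{eq:sweep} tends to $0$ as $T\to\infty$. Sweeps of pieces of smaller dimension are $\cH^k$--null.

Choose numbers $\Theta_\alpha>0$, one for each piece, with sum less than $\Theta$. By induction on dimension, choose a time $T_\sigma\geq0$ for each simplex $\sigma$, at least as large as the times of its faces, with the following property. If $\alpha$ is $\sigma$ or the cone over $\sigma$, then the set
\[E_\alpha=\begin{cases}F_{T_\sigma}\alpha&\text{if }\dim\alpha=k,\\ F_{[T_\sigma,\infty)}\alpha&\text{if }\dim\alpha<k\end{cases}\]
meets $\{w\geq\eta\}$ in measure less than $\Theta_\alpha$. It suffices to homotope the inclusion into $\bigcup E_\alpha$.

For each $\sigma$, let
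\[D_\sigma=\bigcup_{\tau\subset\sigma}\tau\times[T_\tau,T_\sigma]\subset K\times[0,\infty),\]
where $\tau$ runs over all faces including $\sigma$. This set deformation retracts to $\sigma\times\{T_\sigma\}$, so it is contractible, and it contains $D_\tau$ for each face $\tau$. By induction on skeleta there is a map $(\kappa,T)\colon K\to K\times[0,\infty)$ sending each $\sigma$ into $D_\sigma$. Since $\kappa$ preserves each simplex, it is homotopic to the identity of $(K,K_0)$.

By \eqref{eq:deep} and local finiteness, there is a continuous $s\colon K_0\to[0,\infty)$ with $F_t\psi_{s(x)}(\kappa x)\in P_\eps$ for all $t\leq T(x)$. Attach $K_0\times[0,1]$ to $K$ along $K_0\times\{0\}$, and define
\[G(x)=F_{T(x)}(\kappa x)\ \text{ on }K,\qquad G(x,u)=F_{T(x)}\psi_{us(x)}(\kappa x)\ \text{ on }K_0\times[0,1].\]
The image of $G$ lies in $\bigcup E_\alpha$. Here we use that $T(x)=T_\sigma$ whenever $\kappa x$ is interior to a $k$--simplex $\sigma$, and whenever $x\in K_0$ and $\kappa x$ is interior to a $(k-1)$--simplex $\sigma$.

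Shrink $T$ to zero, then shrink $s$ to zero, and then deform $\kappa$ to the identity. Throughout, $K_0\times\{1\}$ maps into $P_\eps$. So $G$ is homotopic to the projection $(K\cup K_0\times[0,1],K_0\times\{1\})\to(K,K_0)$ followed by the inclusion. Precomposing $G$ with a homotopy inverse of this projection finishes the proof.
\end{proof}

\section{Cohomological dimension}\label{sec:cd}

\subsection{The Deformation Theorem}

The \textbf{$m$--content} of a set is the infimum of $\sum(\operatorname{diam}A_i)^m$ over its countable covers $\{A_i\}$. For $E\subset M$, let $\norm{E}_m$ be the supremum over $x\in M$ of the $m$--content of $E\cap B(x,1)$. This quantity is subadditive, and $\norm E_m\leq C\cH^m(E)$. We need the following version of the Federer--Fleming deformation \cite{FF}, which is proved in Appendix \ref{app}.

\begin{theorem}[Deformation]\label{thm:deform}
For $\eps,\rho>0$ there is a constant $C_0=C_0(n,a,\eps,\rho)$ with the following property. Let $1\leq m\leq n+1$, and let $E,W\subset M$ satisfy $M_\eps\subset W$ and $\norm{E\setminus W}_m<\Theta\leq1/C_0$. Then there is a set $E'\supset E\setminus W$ with $\norm{E'}_{m+1}<C_0\Theta$ such that the inclusion
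\[(E\cup W,W)\longrightarrow(E'\cup W^{+\rho},W^{+\rho})\]
factors, up to homotopy of pairs, through a CW pair $(Q,Q_0)$ whose relative cells have dimension less than $m$. In particular, it induces zero on $H_m$ and $H^m$ for all coefficients.
\end{theorem}

\begin{lemma}\label{lem:uniform}
Suppose that $\inf w_k>0$, and let $(K,K_0)$ be a $k$--pair with $K_0=\emptyset$ or $k\geq3$. Then the restriction $H^k(M,M_{2\eps};V)\to H^k(K,K_0;V)$ is zero.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:compress}, the inclusion is homotopic to a map into $(E\cup M_\eps,M_\eps)$ with $\cH^k(E)$ as small as we like. Apply Theorem \ref{thm:deform} with $W=M_\eps$ and $\rho=\eps$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:cd}}

We may assume $k\leq n$. Choose a density realizing $j_X(\Ga)$. Since $\nabla dB_\theta\geq0$, inequality \eqref{eq:index} holds for $k$, and \eqref{eq:df} gives $\inf w_k>0$. A class in $H^k(M;V)$ that vanishes on $M_\eps$ lifts to $H^k(M,M_\eps;V)$. By Lemma \ref{lem:uniform}, applied with $\eps/2$ and $K_0=\emptyset$, it vanishes on the $k$--skeleton of $M$. Hence it is zero.

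Under the hypotheses of Corollary \ref{cor:cd}, for small $\eps$ the thin part is empty or a union of tubes. So $H^k(M_\eps;V)=0$ for $k\geq2$, and the corollary follows. \qed

\subsection{Proof of Theorem \ref{thm:ineq}}

Let $k>\delta+1$ be an integer and let $2\eps\leq\eps_0$. We must show that $H^k(\Ga,\Pi;V)=0$.

If $k=2$, then $\tr_2\nabla dB_\theta\geq1>\delta$, so $j_X(\Ga)=2$. By Lemma \ref{lem:cyclic}, $\Pi$ is empty and every component of $M_\eps$ is homotopy equivalent to a circle. Thus Theorem \ref{thm:main} gives $H^2(\Ga;V)=0$.

If $k\geq3$, then by \eqref{eq:thin} the group $H^k(\Ga,\Pi;V)\cong H^k(M,M_{2\eps};V)$ injects into $H^k(K,K_0;V)$ for a full $k$--pair. If $k>n$, the target is zero. If $k\leq n$, the map is zero by \eqref{eq:hess} and Lemma \ref{lem:uniform}. \qed

\section{Rigidity}\label{sec:rigid}

In this section $X$ is pinched, $\Ga$ is non-elementary, and $\delta=k-1$ for an integer $2\leq k\leq n$. We write $w=w_k$ and fix $\eps\leq\eps_0/4$.

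\subsection{Where contraction fails}

Let $L\subset T_xM$ be a $k$--plane. By \eqref{eq:hess},
\[\tr_L\nabla df=\delta k\tr_{L^\perp}S+\delta\tr_L\cR+\big|df|_L\big|^2.\]
By \eqref{eq:df} and Jensen's inequality, $\big|df|_{L^\perp}\big|^2\leq\delta^2\tr_{L^\perp}S$. Since $k-\delta=1$, we obtain
\begin{equation}\label{eq:defect}
\tr_L\nabla df\geq|\nabla f|^2+\delta\tr_{L^\perp}S+\delta\tr_L\cR .
\end{equation}
In particular $w\geq|\nabla f|^2$.

\begin{lemma}\label{lem:plane}
If $w$ vanishes on a nonempty $k$--dimensional $C^1$ submanifold $D$, then $\Ga$ preserves a totally geodesic subspace $Y\cong\Hy^k$.
\end{lemma}

\begin{proof}
Lift a small connected piece of $D$ to $X$, and let $\Lambda=\supp\mu$. At $x\in D$, choose a $k$--plane $L$ with $\tr_L\nabla df=0$. All three terms on the right of \eqref{eq:defect} vanish. The integrands defining $S$ and $\cR$ are positive semidefinite and continuous in $\theta$, so
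\begin{equation}\label{eq:equality}
\nabla B_\theta(x)\in L,\qquad\nabla_v\nabla B_\theta=v-dB_\theta(v)\nabla B_\theta\qquad(\theta\in\Lambda,\ v\in L).
\end{equation}
By \eqref{eq:hess}, $\nabla df$ is the direct sum of $\delta(I-kS)$ on $L$ and a positive definite form on $L^\perp$. Since $\nabla f=0$ along $D$, its kernel contains $T_xD$. Therefore $T_xD=L$ and $kS=I$ on $L$.

It follows that the $C^1$ fields $\nabla B_\theta$, $\theta\in\Lambda$, span $TD$. So $D$ is $C^2$, and by \eqref{eq:equality} it is totally geodesic.

Fix $x\in D$ and a unit vector $v\in L$, and put $c(t)=\exp_x(tv)$ for small $t$. By \eqref{eq:equality}, the function $y(t)=e^{B_\theta(c(t),x)}$ satisfies $y''=y$. Hence $y=\cosh t+\langle\nabla B_\theta(x),v\rangle\sinh t$. As $f$ is constant on $D$, we have $\int y^{-\delta}d\bar\mu_x=1$. With $s=\tanh t$ this reads
\[\int\big(1+s\langle\nabla B_\theta(x),v\rangle\big)^{-\delta}d\bar\mu_x(\theta)=(1-s^2)^{-\delta/2}.\]
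Expanding in $s$, we see that each moment $\int\langle\nabla B_\theta(x),v\rangle^jd\bar\mu_x$ is independent of $v$. Powers of linear forms span the polynomials, so the image of $\bar\mu_x$ on the unit sphere of $L$ is rotation invariant. Consequently $\Lambda$ is exactly the set of endpoints of the rays from $x$ tangent to $L$.

Take such a ray, and let $J$ be the stable Jacobi field along it with $J(0)\in L$ normal to the ray. By \eqref{eq:equality}, $J'(0)=-J(0)$. The Jacobi equation has the form $J''=AJ$ with $A\geq I$, and so
\[\langle J,J'+J\rangle'\geq|J'+J|^2 .\]
The function $\langle J,J'+J\rangle$ vanishes at $0$ and at infinity. Thus $J=e^{-t}Z$ with $Z$ parallel and $AZ=Z$. Then $\sinh(t)Z$ is also a Jacobi field.

This shows that $\exp_x|_L$ pulls the metric of $X$ back to the hyperbolic metric in polar coordinates. It is therefore a $1$--Lipschitz map $\Hy^k\to X$. By the comparison law of cosines at $x$, it does not decrease distances either. Its image $Y$ is thus a totally geodesic copy of $\Hy^k$ with ideal boundary $\Lambda$, and is $\Ga$--invariant because $\Lambda$ is.
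\end{proof}

\subsection{The ridge}

The form $S$ is $C^1$ with bounded covariant derivative, since the Hessians of Busemann functions are bounded. Let $\lambda_1\geq\dots\geq\lambda_n$ be its eigenvalues. They are Lipschitz functions, as is $|\nabla f|$, and $\lambda_k\leq1/k$. For $0<b<1/k$, define the open set
\[\Omega(b)=\{x\in M:|\nabla f|<b,\ \lambda_k>1/k-b\}.\]

\begin{lemma}\label{lem:small}
For fixed $b$, we have $\norm{\{w<\eta\}\setminus\Omega(b)}_k\to0$ as $\eta\to0$.
\end{lemma}

\begin{proof}
Let $\tau=\sqrt\eta<b$. The set in question is contained in $A=\{|\nabla f|<\tau,\ \lambda_k\leq1/k-b\}$. We work in $X$, with constants independent of $\tau$ and of the point.

Given $x\in A$, choose Busemann functions $h=(h_1,\dots,h_{k-1})$ whose gradients at $x$ are orthonormal eigenvectors for $\lambda_1,\dots,\lambda_{k-1}$. The inequality
\[S\leq(1/k-b)I+\sum dh_i^2\]
holds at $x$. So it holds on $B(x,r)$ up to an error $Cr$.

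Suppose that $y,z\in A\cap B(x,r)$ satisfy $|h(y)-h(z)|\leq r\,d(y,z)$, and let $c$ be the unit speed geodesic between them. The bound on $\nabla dh_i$ gives $|dh_i(c')|\leq Cr$ along $c$. Fix $r=r(b)$ so small that this implies $S(c',c')\leq1/k-b/2$. Then $(f\circ c)''\geq b$ by \eqref{eq:hess}, and hence $d(y,z)\leq2\tau/b$.

We conclude that all $y,z\in A\cap B(x,r)$ satisfy $d(y,z)\leq|h(y)-h(z)|/r+2\tau/b$. Cutting the range of $h$ into cubes of side $\tau$ covers $A\cap B(x,r)$ by $C\tau^{1-k}$ sets of diameter at most $C\tau$. The part of $A$ in a unit ball is covered by boundedly many such balls $B(x,r)$. Thus $\norm A_k\leq C\tau$.
\end{proof}

\begin{lemma}\label{lem:ridge}
There is a $k$--dimensional $C^1$ submanifold $N\subset M$ with the following property. For all small $b_1$, the inclusion of $\Omega(b_1)$ in $M$ is homotopic to a map $\ret\colon\Omega(b_1)\to N$, by a homotopy in which the track of $x$ has length at most $2|\nabla f(x)|$.
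\end{lemma}

\begin{proof}
If $k=n$, take $N=M$. Otherwise, on $\Omega(b_0)$ we have $\lambda_k>1/k-b_0$ and $\lambda_{k+1}<kb_0$. For small $b_0$, the orthogonal projection $\mathsf p$ onto the span of the eigenvectors for $\lambda_{k+1},\dots,\lambda_n$ is therefore $C^1$, with $|\nabla\mathsf p|\leq C$ independently of $b_0$.

Let $Z=\mathsf p\nabla f$. For $v$ in the image of $\mathsf p$, and $b_0$ small, \eqref{eq:hess} gives
\[\langle\nabla_vZ,v\rangle\geq\big(\delta(1-k^2b_0)-Cb_0\big)|v|^2\geq\tfrac12|v|^2 .\]
So $Z$, as a section of the image bundle of $\mathsf p$, is transverse to zero. Its zero set $N\subset\Omega(b_0)$ is a $C^1$ submanifold of dimension $k$.

The same inequality shows that $|Z|$ decays at least as fast as $e^{-t/2}$ along the flow of $-Z$. Hence the trajectory of $x$ has length at most $2|\nabla f(x)|$. If $b_1$ is small enough, the trajectories from $\Omega(b_1)$ stay in $\Omega(b_0/2)$ and converge uniformly to points of $N$. The limit is $\ret$.
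\end{proof}

We call $N$ the \textbf{ridge}. Fix $b_1\leq\eps/2$ as in the lemma, and put
\[U=\Omega(b_1),\qquad\cW=U\cup M_{2\eps}.\]
Fix $b>0$ and $0<\rho\leq\eps/2$ with $\Omega(b)^{+2\rho}\subset U$.

Give $N$ a compatible smooth structure. A regular sublevel set of a smooth approximation to $\inj|_N$ is a closed codimension zero submanifold $O\subset N$ with $N\cap M_{3\eps}\subset O\subset M_{4\eps}$. Let $N_j$ be the components of the closure of $N\setminus O$ in $N$. Each is a $k$--manifold with boundary $N_j\cap O$.

The tracks of points of $U\cap M_{2\eps}$ stay in $M_{3\eps}$. Hence, by excision, the map $H_k(\cW,M_{2\eps})\to H_k(M,M_{4\eps})$ factors as
\begin{equation}\label{eq:factor}
H_k(\cW,M_{2\eps})\cong H_k(U,U\cap M_{2\eps})\xrightarrow{\ \ret_*\ }H_k(N,O)\longrightarrow H_k(M,M_{4\eps})
\end{equation}
for all coefficients. The dual factorization holds in cohomology.

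\subsection{Homological Rigidity}

\begin{proposition}\label{prop:hom}
If $H_k(M,P_\eps;V)\neq0$ for some $V$, then $\Ga$ preserves a totally geodesic $Y\cong\Hy^k$, and $Y/\Ga$ has finite volume.
\end{proposition}

\begin{proof}
We suppress the coefficients. Let $z$ be a nonzero class, carried by a finite $k$--pair.

\emph{Step 1: flowing the cycle.}
Let $E_t$ be the union of the images of the pieces under $F_t$, and put $E_{\geq T}=\bigcup_{t\geq T}E_t$. Extend the cycle along the cones to a depth at which \eqref{eq:deep} holds up to time $t$, and apply $F_t$. This gives a class $z_t\in H_k(E_t\cup M_\eps,M_\eps)$ which represents $z$ and does not depend on the depth. The classes $z_t$ with $t\geq T$ all agree in $H_k(E_{\geq T}\cup M_\eps,M_\eps)$.

If $k<n$, then $w_{k+1}\geq\delta$ by \eqref{eq:hess}. The $k$--dimensional pieces have finite total volume, so the Jacobian bound for sweeps in \S\ref{sec:pieces} gives
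\[\cH^{k+1}(E_{\geq T})\leq Ce^{-\delta T}.\]
This is trivially true if $k=n$. Put $\Theta_1=1/C_0(n,a,\eps,\rho)$, and fix $T$ with $\norm{E_{\geq T}}_{k+1}<\Theta_1/3$.

\emph{Step 2: moving the cycle to where $w$ is small.}
For $0<\eta\leq\rho$, put
\[U_\eta=\big(\Omega(b)\cap\{w<\eta\}\big)^{+\eta},\qquad W_\eta=M_\eps\cup\big(\Omega(b)\cap\{w<\eta\}\big).\]
For $\eta'\leq\eta$ we have
\[E_t\setminus W_\eta\subset\big(E_t\cap\{w\geq\eta'\}\big)\cup\big(\{w<\eta'\}\setminus\Omega(b)\big).\]
Choose first $\eta'$ by Lemma \ref{lem:small}, and then $t\geq T$ by \eqref{eq:top}. In this way $\norm{E_t\setminus W_\eta}_k$ can be made as small as we like.

Apply Theorem \ref{thm:deform} with $m=k$ and with $\eta$ in place of $\rho$. We obtain a set $E'_\eta$ with $\norm{E'_\eta}_{k+1}<\Theta_1/3$ such that $z_t$ dies in $H_k(E'_\eta\cup W_\eta^{+\eta},W_\eta^{+\eta})$. So there is a class
\[\zeta_\eta\in H_k(W_\eta^{+\eta},M_\eps)\]
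which agrees with $z_t$ in $H_k(E'_\eta\cup W_\eta^{+\eta},M_\eps)$.

\emph{Step 3: the result is independent of $\eta$.}
Let $W=W_\rho^{+\rho}$ and $E=E_{\geq T}\cup E'_\eta\cup E'_\rho$. Then $\norm E_{k+1}<\Theta_1$. The class $\zeta_\eta-\zeta_\rho\in H_k(W,M_\eps)$ dies in $H_k(E\cup W,M_\eps)$, so it is the boundary of an element of $H_{k+1}(E\cup W,W)$. By Theorem \ref{thm:deform} with $m=k+1$, that element dies in $H_{k+1}(M,W^{+\rho})$. Therefore $\zeta_\eta=\zeta_\rho$ in $H_k(W^{+\rho},M_\eps)$.

Since $W^{+\rho}\subset\cW$, the factorization \eqref{eq:factor} sends all the $\zeta_\eta$ to a single class
\[\zeta\in H_k(N,O)=\bigoplus_jH_k(N_j,\partial N_j).\]
This class is nonzero by \eqref{eq:thin}. Choose $j$ for which its component is nonzero, and let $D$ be the interior of $N_j$. Then $\zeta$ has nonzero local degree at every point of $D$, so every cycle representing $\zeta$ covers $D$.

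By excision, $\zeta$ is the image under $\ret$ of a relative cycle in $U_\eta$. Hence $D\subset\ret(U_\eta)$ for every $\eta$. On $U_\eta$ we have $|\nabla f|\leq\sqrt\eta+C\eta$. So Lemma \ref{lem:ridge} places each point of $D$ within $2\sqrt\eta+C\eta$ of $\{w<\eta\}$. Letting $\eta\to0$ gives $w=0$ on $D$, and Lemma \ref{lem:plane} provides $Y$.

\emph{Step 4: finite volume.}
Let $P'$ be the union of the cusps of the connected $k$--manifold $M'=Y/\Ga$. Both $H_k(M',P')$ and $H_k(M,P_\eps)$ compute the homology of $\Ga$ relative to all its maximal parabolic subgroups. So $H_k(M',P')\neq0$, and a nonzero class has nonzero local degree at some point of $M'\setminus P'$. Extending a representative along the entire cones gives a locally finite cycle of finite volume. Its local degree is nonzero at one point of $M'$, hence at every point. Thus it covers $M'$.
\end{proof}

\subsection{From homology to cohomology}

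Put $W=M_\eps\cup\Omega(b)$, so that $W^{+\rho}\subset\cW$. Let $(K,K_0)$ be a $k$--pair with $K_0=\emptyset$ or $k\geq3$. Choose $\eta$ by Lemma \ref{lem:small} and then apply Proposition \ref{prop:compress}. This homotopes the inclusion of $(K,K_0)$ to a map with image $E$ for which $\norm{E\setminus W}_k$ is as small as we like. By Theorem \ref{thm:deform}, the inclusion therefore factors up to homotopy as
\begin{equation}\label{eq:Q}
(K,K_0)\longrightarrow(Q,Q_0)\longrightarrow(M,\cW),
\end{equation}
where the relative cells of $(Q,Q_0)$ have dimension less than $k$.

\begin{proposition}\label{prop:coh}
If $k\geq3$ and $H_k(M,P_\eps;V)=0$ for all $V$, then $H^k(\Ga,\Pi;V)=0$ for all $V$.
\end{proposition}

\begin{proof}
By \eqref{eq:thin}, $H_k(M,M_{4\eps};V)=0$ for all $V$, and we must show that every $c\in H^k(M,M_{4\eps};V)$ is zero. We first claim that $c$ vanishes in
\[H^k(N,O;V)=\prod_jH^k(N_j,\partial N_j;V).\]

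By Poincar\'e--Lefschetz duality, the $j$th factor is the locally finite homology of $N_j$ in degree zero, with twisted coefficients. If $N_j$ is non-compact, this group is zero.

If $N_j$ is compact, then $H_k(N_j,\partial N_j;V^*)=\operatorname{Hom}(H^k(N_j,\partial N_j;V),\Q/\Z)$, because the cellular chains are finitely generated. A nonzero restriction of $c$ would then pair nontrivially with a homology class. This is impossible, since that class maps into $H_k(M,M_{4\eps};V^*)=0$. The claim follows.

By the dual of \eqref{eq:factor}, $c$ vanishes on $(\cW,M_{2\eps})$. Its image in $H^k(M,M_{2\eps};V)$ thus lifts to $H^k(M,\cW;V)$. By \eqref{eq:Q}, $c$ vanishes on a full $k$--pair, and so $c=0$ by \eqref{eq:thin}.
\end{proof}

For $k=2$ this argument is not available, because tubes contribute to $H_2(M,M_\eps)$. We use \eqref{eq:Q} in a different way.

\begin{proposition}\label{prop:fp}
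If $\delta(\Ga)=1$ and $\Ga$ is finitely generated, then $\Ga$ is finitely presented.
\end{proposition}

\begin{proof}
Let $Z$ be the double mapping cylinder of $N\leftarrow O\to M_{4\eps}$, with its natural map to $M$. The space $\cW$ is homotopy equivalent to the double mapping cylinder of $U\leftarrow U\cap M_{2\eps}\to M_{2\eps}$. Using $\ret$ and its tracks, we see that $\cW\to M$ factors up to homotopy through $Z$.

Apply \eqref{eq:Q} with $K=M^{(2)}$ and $K_0=\emptyset$. Attach the relative cells of $(Q,Q_0)$, which have dimension $0$ or $1$, to $Z$ by means of $Q_0\to\cW\to Z$. The inclusion $M^{(2)}\to M$ factors up to homotopy through the resulting space $Z'$. So $\Ga$ embeds in the fundamental group of a component of $Z'$.

Up to homotopy, $Z'$ is a graph of spaces. Its vertex spaces are points, the surfaces $N_j$, and the components of $M_{4\eps}$, which are homotopy circles by Lemma \ref{lem:cyclic}. Its edge spaces are points and the boundary components of the $N_j$.

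A boundary circle that is null-homotopic in $M$ is already null-homotopic in its component of $M_{4\eps}$. We may cap it off with a disk, both in $N_j$ and as an edge space, without changing the fundamental group. Every other boundary circle has infinite order in $\Ga$. So now all edge groups inject.

By Bass--Serre theory, $\Ga$ acts on a tree with cyclic edge stabilizers and with vertex stabilizers that are fundamental groups of surfaces. We conclude as in \cite{KS}. Being finitely generated, $\Ga$ acts cocompactly on a subtree. Its vertex stabilizers there are finitely generated, because $\Ga$ and the edge stabilizers are. Finitely generated fundamental groups of surfaces are finitely presented, and hence so is $\Ga$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rigid} and Corollaries \ref{cor:Kap} and \ref{cor:free}}

Suppose that $\cd_R(\Ga,\Pi)=\delta+1=k$. Then $2\leq k\leq n$, and $H^k(\Ga,\Pi;V)\neq0$ for some $V$. If $k\geq3$, the theorem follows from Propositions \ref{prop:coh} and \ref{prop:hom}.

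Now let $\delta=1$ and let $\Ga$ be finitely generated. By Lemma \ref{lem:cyclic}, $\Pi=\emptyset$ and $H_2(\Ga;V)$ injects into $H_2(M,P_\eps;V)$. If the latter group is nonzero for some $V$, then Proposition \ref{prop:hom} shows that $\Ga$ is a lattice in a totally geodesic $\Hy^2$. It is then cocompact or free.

Otherwise, the augmentation ideal $\Delta\subset\Z\Ga$ satisfies $\operatorname{Tor}_1^{\Z\Ga}(V,\Delta)=H_2(\Ga;V)=0$ for all $V$, so it is flat. By Proposition \ref{prop:fp} it is a finitely presented module, and hence projective. Thus $\cd(\Ga)\leq1$, and $\Ga$ is free by the Stallings--Swan theorem \cite{Sta,Swan} that groups of cohomological dimension at most one are free.

This proves the case $k=2$ of Theorem \ref{thm:rigid} and the second part of Corollary \ref{cor:free}. The first part follows from Lemma \ref{lem:cyclic}, Theorem \ref{thm:ineq} and Stallings--Swan.

For Corollary \ref{cor:Kap}, use Selberg's lemma to pass to a torsion-free subgroup of finite index. This does not affect the exponent, the limit set or geometric finiteness. If the subgroup is non-elementary, apply Theorems \ref{thm:ineq} and \ref{thm:rigid}. If it is hyperbolic and cyclic, then $d=\delta=0$, it is convex cocompact, and the limit set is a $0$--sphere. If it is parabolic, then $d\leq0<\delta$. If it is trivial, then $d=-1<\delta$. \qed

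\section{An infinitely generated example}\label{sec:example}

\subsection{The group}

Let $1>\ell_0>\ell_1>\cdots>0$ be lengths to be chosen later. For $i\geq0$, let $\Sigma_i$ be the hyperbolic pair of pants with one \textbf{long} boundary geodesic, of length $\ell_i$, and two \textbf{short} ones, of length $\ell_{i+1}$. Let $c_i$ be an oriented circle of length $\ell_i$. Glue the long boundary of $\Sigma_i$ isometrically to $c_i$, and both short boundaries to $c_{i+1}$, so that $\partial\Sigma_i=c_i-2c_{i+1}$.

The result is an aspherical $2$--complex $\Sigma$. Put $G=\pi_1\Sigma$. The classes $c_i$ generate a copy of $\Z[1/2]$ in $H_1(G)$. Hence $G$ is neither finitely generated nor free, and $\cd(G)=2$ by Stallings--Swan.

The universal cover of $\Sigma$ is a tree of convex planar sheets, with three sheets along each lift of $c_i$ for $i\geq1$. Fix a cyclic order on the three boundary circles glued to each such $c_i$. Develop the cover into $\Hy^3$ so that each sheet is isometric and totally geodesic, and adjacent sheets meet at angles $2\pi/3$ in the given cyclic order. The developing map is unique up to orientation-preserving isometry, so it defines an action of $G$ on $\Hy^3$. Let $o$ be a point on a lift of $c_0$.

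\subsection{Proof of Theorem \ref{thm:example}}

We choose the $\ell_i$ so that $\sum_{g\in G}e^{-d(o,go)}<\infty$.

Each $g\in G$ is represented by a unique path of the following kind. It alternates between segments of the circles $c_i$, of lengths $s_0,\dots,s_m\geq0$, and orthogeodesics $\omega_1,\dots,\omega_m$ of the pants, of lengths $d_1,\dots,d_m$. Consecutive orthogeodesics lift to different sheets. If $\ell_0$ is small, then all the $d_j$ are large by the collar lemma.

Points of $\omega_j$ and $\omega_{j+1}$ at distances $u$ and $u'$ from their common line are at a distance $d$ in $\Hy^3$ given by
\[\cosh d=\cosh u\cosh u'\cosh s_j+\tfrac12\sinh u\sinh u'.\]
Thus $d\geq u+u'+s_j-\log8$. Consider the chain formed by $o$, the midpoints of the $\omega_j$, and $go$. When $m\geq1$, this estimate shows that its segments are long and that its consecutive Gromov products are uniformly bounded. Such a chain in a hyperbolic space loses a bounded amount of length at each vertex \cite[Ch 5]{GH}. So, with $C$ universal,
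\[d(o,go)\geq\sum d_j+\sum s_j-C(m+1).\]

For an orthogeodesic $\omega$ of length $d$ starting on a boundary circle of length $\ell$, put
\[p(\omega)=\frac{2\log\coth(d/2)}{\ell}\geq\frac{4e^{-d}}{\ell}.\]
By Basmajian's decomposition \cite{Bas}, this is the proportion of the circle whose normal rays first hit the boundary in the homotopy class of $\omega$. In particular, the weights from each boundary circle sum to at most $1$. Once the $\omega_j$ are fixed, each signed length $s_j$ ranges over a coset of $\ell\Z$, where $\ell$ is the length of the circle containing the segment. This contributes a factor of at most $4/\ell$. Therefore
\begin{equation}\label{eq:series}
\sum_{g\in G}e^{-d(o,go)}\leq\frac{C}{\ell_0}\sum_{m\geq0}C^m\sum_{\omega_1,\dots,\omega_m}\prod_jp(\omega_j).
\end{equation}

Call $\omega$ \textbf{cheap} if it ends on a short boundary. By reversing paths, the cheap orthogeodesics from the long boundary of $\Sigma_i$ have total weight at most $2\ell_{i+1}/\ell_i$.

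The total weight of the cheap orthogeodesics from a short boundary also tends to $0$ as $\ell_{i+1}\to0$ with $\ell_i$ fixed. Indeed, the pants converge to a surface with two cusps and one boundary geodesic, whose limit set has measure zero. So almost every ray out of a cusp crosses that boundary geodesic transversally, and this is an open condition. Given $\kappa\in(0,1)$, we can thus choose the $\ell_i$ inductively so that the cheap weight from every boundary circle is at most $\kappa$.

In a path as above, the steps from short to long boundaries are as numerous as those from long to short boundaries, since the path is closed. The latter are cheap. A step from a long boundary to itself is either the first step or follows a cheap one. Hence at least $(m-1)/3$ steps are cheap. Specifying the initial boundary circle of each step, and whether the step is cheap, bounds the inner sum in \eqref{eq:series} by $6^m\kappa^{(m-1)/3}$. So the series converges for small $\kappa$.

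As $G$ is torsion-free, the action is faithful, with discrete non-elementary image $\Ga$, and $\delta(\Ga)\leq1$. By Lemma \ref{lem:cyclic}, $\Pi=\emptyset$. Since $\cd(\Ga)=2$, Theorem \ref{thm:ineq} gives $\delta(\Ga)=1$. \qed

\appendix

\section{Proof of Theorem \ref{thm:deform}}\label{app}

We use a nerve with a barycentric map, as in \cite[Appendix A]{CMW}. The radial projections are those of \cite{FF}, estimated with content in place of measure (compare \cite{LLNR}). Constants depend only on $n,a,\eps,\rho$.

\subsection*{The nerve}
Let $A=M\setminus W$ and $r=\min(\eps,\rho,1)/10$. Take the open balls of radius $r$ about the points of a maximal $r/2$--separated subset of $A$. They cover $\overline A$. Since $\inj\geq\eps$ on $A$, volume comparison bounds the number of them meeting any ball of radius $3$. Complete them to a locally finite cover of $M$ by adding embedded balls of radius at most $r$ that miss $A$.

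Lift the cover to $X$, and let $\cN$ be the quotient of its nerve by $\Ga$. This is a locally finite complex of regular Euclidean simplices. For the balls $B(x_i,r_i)$, normalizing the functions $\max(0,r_i-d(\cdot,x_i))$ gives a map $\nu\colon M\to\cN$. On $A$, boundedly many of these functions are nonzero and their sum is at least $r/2$. So the coordinates of $\nu$ are uniformly Lipschitz on $A$.

Define $\beta\colon\cN\to M$ by sending the point with coordinates $(t_i)$ to the barycenter of $\sum t_i\delta_{x_i}$, computed in $X$. Barycenters lie in the convex hull of the support, and are $1$--Lipschitz for the $L^1$--Wasserstein distance \cite[\S6]{Stu}. Hence $\beta$ is uniformly Lipschitz on simplices of bounded dimension, and $\beta\nu$ is uniformly locally Lipschitz on $A$. Moreover, if the balls of a simplex $\sigma$ share a point $y$, then $\beta(\sigma)\subset B(y,r)$.

Let $Q_0$ be the subcomplex of simplices whose balls share a point over $W$. Then $\nu(W)\subset Q_0$ and $\beta(Q_0)\subset W^{+r}$. A simplex outside $Q_0$ involves only balls of the first kind. So such simplices have bounded dimension and boundedly many cofaces, and boundedly many of them have $\beta$--image meeting a given unit ball. Put $Q=Q_0\cup\cN^{(m-1)}$.

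\subsection*{The homotopy}
First move each $x\in E\cup W$ along the geodesic to $\beta\nu(x)$. This keeps $W$ inside $W^{+r}$.

We use the following observation to estimate the sets swept out. Suppose that a set has diameter at most $Cs$, with $s\leq1$, at every time of a homotopy whose tracks have bounded speed. Then its trace is covered by $\lceil1/s\rceil$ sets of diameter $Cs$, and so has $(m+1)$--content at most $Cs^m$. By convexity of the distance function in $X$, it follows that the trace of $E\setminus W$ in this first stage has $\norm\cdot_{m+1}\leq C\Theta$.

The set $\nu(E)$ has $m$--content at most $C\Theta$ in each open simplex outside $Q_0$. We push it into $Q$ by descending induction on the dimension $d\geq m$, preserving this property with a larger constant.

Let $\sigma$ be a $d$--simplex outside $Q_0$. Cover the part of the current set in its interior by balls $B(y_i,s_i)$ with $\sum s_i^m\leq C\Theta$. Let $B\subset\sigma$ be the concentric ball of half the inradius. If $\Theta$ is small, the doubled balls $B(y_i,2s_i)$ fill less than a third of $B$, because $d\geq m$. Choose $p\in B$ outside them.

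If $d>m$, then $\int_B|p-y|^{-m}dp\leq C$ for all $y$. So we may choose $p$ so that also
\[\sum_i\Big(\frac{s_i}{|p-y_i|}\Big)^m\leq C\Theta .\]
Now deform radially from $p$ onto $\partial\sigma$. At every time, the image of $B(y_i,s_i)\cap\sigma$ has diameter at most $Cs_i/|p-y_i|$. For $d>m$, this shows that the final image has $m$--content at most $C\Theta$, and that the trace has $(m+1)$--content at most $C\Theta$. Each face outside $Q_0$ receives points from boundedly many simplices, so the induction continues. For $d=m$, the image lies in $\cN^{(m-1)}$ and the trace has zero $(m+1)$--content.

Each stage fixes $Q_0$ and is continuous on the set being deformed, since that set avoids the centers and $\cN$ is locally finite. We obtain a map $\pi\colon(E\cup W,W)\to(Q,Q_0)$ and a homotopy from the inclusion to $\beta\pi$.

Let $E'$ be the union of the geodesic trace of $E\setminus W$, the $\beta$--images of the radial traces, and the $\beta$--images of the simplices of $Q$ outside $Q_0$. The last of these sets has zero $(m+1)$--content, so $\norm{E'}_{m+1}\leq C\Theta$. The homotopy and the map $\beta|_Q$ take values in the pair $(E'\cup W^{+\rho},W^{+\rho})$, as required. \qed

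\end{document}
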